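# Smooth rationally connected varieties are strongly rationally connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be a smooth, not necessarily proper, variety in characteristic zero. We prove that if $U$ contains one very free rational curve, then it contains one through every point. This answers a question of Kollár in characteristic zero. Together with a recent theorem of Zheng Xu, it shows that the smooth locus of a log Fano variety of any dimension is strongly rationally connected, which Chenyang Xu proved for surfaces. We also show that a smooth family of open rationally connected varieties over a projective complex curve has an algebraic section whenever it has a continuous one, and we deduce a strong approximation theorem.

## 1. Introduction

The ground field $k$ is algebraically closed of characteristic zero. Varieties are irreducible, of positive dimension, and quasi-projective (but see Remark 4.1).

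Let $U$ be a smooth variety. A morphism $g:\mathbb P^1\to U$ is *very free* if $g^*T_U$ is ample. We call $U$ *rationally connected* if it contains a very free curve. This is equivalent to two general points of $U$ lying on a complete rational curve in $U$ [Ko, IV.3]. Following Hassett and Tschinkel [HT], we call $U$ *strongly rationally connected* if every point of $U$ lies on a very free curve in $U$.

### Previous results

For proper $U$ the two notions agree, by Kollár–Miyaoka–Mori [KMM]. Whether they agree in general is a question raised by Kollár [Ko, IV.3.9.5]. The following cases were known.

- C. Xu [CXu] proved that the smooth locus of a log del Pezzo surface is strongly rationally connected. This was conjectured in [HT], and special cases appear in [HT] and [Kn]. Its rational connectedness is due to Keel–McKernan [KM].
- C. Xu also answered Kollár's question for smooth loci of projective surfaces with Du Val singularities. He did the same for smooth loci of projective varieties with isolated quotient singularities, provided that very free curves are already known to miss only finitely many smooth points.
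- Chen and Shokurov [CS] proved that smooth loci of complete toric varieties are strongly rationally connected. They stated the expectation that this holds for all varieties of Fano type.

In higher dimension, following work of Jovinelly–Lehmann–Riedl (see [JLR]), Z. Xu recently proved the following.

**Theorem** ([ZXu], Theorem 1.1 and the consequence stated after it). *The smooth locus of a klt Fano variety is rationally connected.*

This gives very free curves through general points. To my knowledge, the statement for every smooth point was open from dimension three on, and Kollár's question was open even for surfaces.

### New results

**Theorem A.** *Let $U$ be a smooth rationally connected variety over $k$.*

*(a) $U$ is strongly rationally connected. In fact, every finite subset of $U$ lies on a very free curve in $U$.*

*(b) Let $X$ be any variety containing $U$ as an open subset. Let $x_1,\dots,x_r\in X$, and let $t_1,\dots,t_r\in\mathbb P^1$ be distinct. Then there is a nonconstant morphism $f:\mathbb P^1\to X$ with*
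$$f(t_i)=x_i\ \text{ for all } i,\qquad f(\mathbb P^1\setminus\{t_1,\dots,t_r\})\subset U.$$

There is no hypothesis on the dimension, the canonical class, or the singularities of $X$.

**Corollary B.** *Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ ample. Then $X^{\rm sm}$ is strongly rationally connected. Moreover, let $Z\subset X$ be closed of codimension at least two, and let $x_1,\dots,x_r\in X$ be arbitrary, possibly singular, points. Then there is a complete rational curve $C$ through all the $x_i$ with $C\setminus\{x_1,\dots,x_r\}\subset X^{\rm sm}\setminus Z$.*

Strong rational connectedness was introduced in order to approximate sections of fibrations. For that problem we prove the following. Two sections *agree to order $m$* at a point $s$ if they agree modulo $\mathfrak m_s^m$. Topological terms refer to the classical topology.

**Theorem C.** *Let $\pi:X\to B$ be a morphism from a complex variety to a smooth projective curve. Let $Y\subset X$ be a dense Zariski open subset on which $\pi$ is smooth. Assume that $Y_b$ is a rationally connected variety for all but finitely many $b$. Fix a finite set $S\subset B$ and an integer $m\ge1$. Call a section of $\pi$ $S$-integral if it maps $B\setminus S$ into $Y$.*

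*(a) Let $u$ be a continuous $S$-integral section that is holomorphic near $S$. Then some algebraic $S$-integral section agrees with $u$ to order $m$ at each point of $S$. In particular, $Y\to B$ has an algebraic section if and only if it has a continuous section.*

*(b) For each $s\in S$, let $\gamma_s:\operatorname{Spec}\widehat{\mathcal O}_{B,s}\to X$ be a formal section whose generic point maps into $Y$. Then some algebraic $S$-integral section agrees with every $\gamma_s$ to order $m$, in each of the following cases:*

1. *$\pi(Y)\supset B\setminus S$, and $Y_b$ is simply connected for all but finitely many $b$;*
2. *$X=Y$, all fibres are connected, and $\pi$ has a continuous section.*

Part (a) is a form of the Graber–Harris–Starr theorem [GHS] for nonproper fibres. Over $\mathbb C$, case (2) strengthens [HT, Theorem 15], which requires every fibre to be strongly rationally connected.

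**Corollary D.** *Let $F=\mathbb C(B)$, and let $U$ be a smooth, geometrically rationally connected variety over $F$, not necessarily proper. Assume that the general fibre of a model of $U$ over $B$ is simply connected. Then $U(F)$ is dense in the adelic space $U(\mathbf A_F)$, with no place omitted. This applies to the complement of any closed subset of codimension at least two in a smooth projective geometrically rationally connected $F$-variety.*

For projective $U$, Corollary D is the weak approximation conjecture over $\mathbb C(B)$, and I do not claim that case as new. Cao and Tian [CT] report that it can be proved by recent complex analytic methods, and they announce a general proof by Starr and Tian.

The preprint [ZXu] is used only for Corollary B in dimension at least three. Positive characteristic is not treated.

### Method and credit

C. Xu specializes a very free curve until it reaches the given point, and then smooths the limit on a Deligne–Mumford stack. We use no degeneration.

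Let $U^0$ be the union of the very free curves in $U$. Its fundamental group is finite. Take a holomorphic disc through a point $x$, with its punctured disc in $U^0$. After a ramified cover, the boundary of this disc bounds a *continuous* disc in $U^0$. We obtain a continuous sphere through $x$ that fails to be holomorphic only inside $U^0$, where very free curves are available. We make it holomorphic by grafting many of these curves onto it.

The grafting method is due to Gournay [Go], following ideas of Taubes and Donaldson. Steps 2 and 3 of Section 3, and the small-area estimate in Step 4, follow the form given to it by Du–Guo–Xie [DGX]; see also the account of Hu–Wu [HW, §2]. Those papers treat compact targets or proper submersions.

Here we prove a nonproper version. It needs spheres only where the initial section is not holomorphic, and it creates no new intersections with the boundary. We also use a parameter bundle of large rank, so that no auxiliary algebraic section or Chern class condition is required. The proof is given in full and uses no statement from those papers.

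## 2. Preliminaries

We use resolution of singularities, Chow's theorem, Schauder's fixed point theorem, and the following standard facts.

**(F1)** [Ko, II.1.7] Let $Y\to B$ be a smooth quasi-projective morphism, with $B$ a smooth curve or a point. Let $D\subset\mathbb P^1$ be a finite subscheme. If $g:\mathbb P^1\to Y_b$ satisfies $H^1(\mathbb P^1,g^*T_{Y_b}(-D))=0$, then the restriction morphism
$$\operatorname{Hom}_B(\mathbb P^1\times B,Y)\to \operatorname{Hom}_B(D\times B,Y)$$
is smooth at $[g]$. The vanishing holds if $g$ is very free and $D$ has length at most two. The source is a countable disjoint union of quasi-projective schemes.

**(F2)** [Ko, II.3.7] A general deformation of a very free curve is very free and misses a given closed subset of codimension at least two.

**(F3)** [Ve, Corollaire 5.1] A dominant morphism of complex varieties is a locally trivial topological fibre bundle over a dense Zariski open subset of the target.

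**(F4)** [MS, Appendices B and C] Let $E$ be a holomorphic vector bundle on a compact Riemann surface $B$ with $H^1(B,E)=0$. Then
$$\bar\partial:W^{1,4}(B,E)\to L^4(B,\Lambda^{0,1}\otimes E)$$
has a bounded right inverse $Q$. The inclusion $W^{1,4}(B,E)\subset C^0(B,E)$ is compact.

**Lemma 2.1.** *Let $U$ be a smooth rationally connected complex variety, and let $U^0$ be the union of the images of its very free curves. Then $U^0$ is a dense Zariski open subset, and $\pi_1(U^0)$ is finite.*

*Proof.* This is a standard argument of Campana and Kollár. Let $\mathcal H\subset\operatorname{Hom}(\mathbb P^1,U)$ be the open subscheme of very free maps. By (F1), the map $g\mapsto(g(0),g(\infty))$ is smooth on $\mathcal H$. The set $U^0$ is the image of $g\mapsto g(0)$, so it is open. By definition, every very free curve of $U$ lies in $U^0$.

Fix $x_0\in U^0$, and let $M$ be a connected component of the smooth scheme $\{g\in\mathcal H:g(0)=x_0\}$. The map $e:M\to U^0$, $g\mapsto g(\infty)$, is smooth, hence dominant. Moving the evaluation point along a path from $\infty$ to $0$ shows that $e$ is homotopic to a constant map.

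By (F3), $e$ is a fibre bundle over a dense Zariski open set $U'\subset U^0$. Its fibre has finitely many connected components. So the image of $\pi_1(e^{-1}(U'))$ has finite index in $\pi_1(U')$. The map $\pi_1(U')\to\pi_1(U^0)$ is surjective because $U^0$ is smooth, and it kills this finite index subgroup. ∎

Now let $\pi:Y\to B$ be a holomorphic submersion to a Riemann surface, with fibres of dimension $n\geq1$. A *product chart* is an open set $W\cong\Delta\times\Omega$ on which $\pi$ is the first projection, where $\Delta\subset B$ is a coordinate disc and $\Omega\subset\mathbb C^n$ is an open ball. We write its points as $(z,y)$ and call $y$ the *fibre coordinate*. The Euclidean norm is written $\|\cdot\|$.

**Definition 2.2.** A point $x$ is *flexible in $Y$* if there are a product chart $W\subset Y$ containing $x$, a number $R>0$, and a holomorphic map
$$G:W\times\{\xi\in\mathbb C^n:\|\xi\|<R\}\times\mathbb P^1\longrightarrow Y$$
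such that
$$\pi(G(z,y,\xi;w))=z,\qquad G(z,y,\xi;0)=(z,y),\qquad \partial_wG(z,y,\xi;0)=(0,\xi).$$

Flexible points form an open set. Replacing $G$ by $G(z,y,\xi/\lambda;\lambda w)$, we can make $R$ as large as we wish without changing $W$. For $(z,y,\xi)$ in a fixed compact set and $|w|$ small, the point $G(z,y,\xi;w)$ lies in $W$ and has fibre coordinate
$$y+\xi w+O(|w|^2),\tag{1}$$
with a uniform constant.

**Lemma 2.3.** *Let $Y\to B$ be a smooth morphism from a complex variety to a smooth curve. If $x\in Y_b$ lies on a very free curve in $Y_b$, then $x$ is flexible in $Y$.*

*Proof.* Choose a very free $g:\mathbb P^1\to Y_b$ with $g(0)=x$. Replace $g(w)$ by $g(w^2)$. The new map is still very free, and $g'(0)=0$.

For $D=2[0]$, the scheme $\operatorname{Hom}_B(D\times B,Y)$ is the total space of $T_{Y/B}$. By (F1), the restriction morphism is smooth at $[g]$, and it sends $[g]$ to $(x,0)$. It therefore has a holomorphic section near $(x,0)$. Composing this section with the universal map gives $G$. ∎

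## 3. From continuous to holomorphic sections

**Proposition 3.1.** *Let $\pi:X\to B$ be a holomorphic submersion to a compact connected Riemann surface, with fibres of dimension $n\geq 1$. Let $Y\subset X$ be the complement of a closed analytic subset, and let $S\subset B$ be finite. Let $u:B\to X$ be a continuous section such that*

- *$u$ is holomorphic near $S$;*
- *for every $z\notin S$, the point $u(z)$ lies in $Y$ and is flexible in $Y$.*

*Then for every $m\geq1$ there is a holomorphic section $f$ that agrees with $u$ to order $m$ at each point of $S$ and satisfies $f(B\setminus S)\subset Y$.*

*Proof.*

**Step 0. Reductions.** We may assume that $u$ is smooth. Indeed, work successively in finitely many product charts away from $S$. In each one, replace the fibre coordinate $y$ of $u$ by $(1-\chi)y+\chi\tilde y$, where $\chi$ is a cutoff function and $\tilde y$ is a close smooth approximation of $y$. This leaves $u$ unchanged near $S$. It preserves the second hypothesis because flexibility is an open condition.

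For each $s\in S$, choose a holomorphic function $\kappa_s$ near $u(s)$ that vanishes on $X\setminus Y$ and satisfies $\kappa_s\circ u\not\equiv0$. This is possible because $u$ maps a punctured neighbourhood of $s$ into $Y$. Increasing $m$, we assume
$$m>\operatorname{ord}_s(\kappa_s\circ u)\qquad\text{for all }s\in S.\tag{2}$$

**Step 1. A family of perturbations of $u$.** Fix a holomorphic line bundle $L$ on $B$ with $H^1(B,L)=0$. Cover $B$ by coordinate discs $B_1,\dots,B_\ell$ with the following properties:

- $u(\overline{B_i})$ lies in a product chart $P_i$;
- $L$ has a holomorphic frame near $\overline{B_i}$;
- each $s\in S$ lies in exactly one $\overline{B_i}$, and is the centre $z=0$ of that disc.

Take a smooth partition of unity $(\chi_i)$ with $\chi_i$ compactly supported in $B_i$. If $B_i$ is centred at a point of $S$, replace $\chi_i$ by $z^m\chi_i$. The resulting functions have no common zero outside $S$.

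Put $E=(L^{\oplus n})^{\oplus\ell}$, so that $H^1(B,E)=0$. Fix Hermitian metrics on $B$ and $E$. Write points of $E$ as $(z,q)$ with $q=(q_1,\dots,q_\ell)$, and put $E(\rho)=\{(z,q):|q|\le\rho\}$. Over $B_i$, use the frame of $L$ to regard $q_i$ as a vector in $\mathbb C^n$.

Define $p_0=u(z)$, and successively
$$p_i=\begin{cases}p_{i-1}+\chi_i(z)q_i,&z\in B_i,\\ p_{i-1},&z\notin B_i.\end{cases}$$
Here addition is performed in the fibre coordinate of $P_i$. Set $\Phi(z,q)=p_\ell$.

By compactness, $\Phi$ is defined near the zero section of $E$. It is a smooth map to $X$ over $B$, it is holomorphic in $q$, and $\Phi(z,0)=u(z)$. For $z\in B_i$, its derivative in the direction of $q_i$ at $q=0$ is $\chi_i(z)$ times the identity, in the chart $P_i$. Hence the fibre derivative
$$D_q\Phi(z,0):E_z\to T_{X/B,u(z)}$$
is surjective for every $z\notin S$.

Near a point $s\in S$, in the corresponding chart $P_i$, we have
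$$\Phi(z,q)=u(z)+z^mq_i.\tag{3}$$
This is holomorphic in $(z,q)$. For bounded $q$ we also have
$$\kappa_s(\Phi(z,q))=\kappa_s(u(z))+O(|z|^m).$$
By (2), this is nonzero for all small $z\ne0$.

We can therefore choose a union $O$ of small open discs around the points of $S$, with disjoint closures, such that (3) holds near $\overline O$, and $\Phi(z,q)\in Y$ for $z\in\overline O\setminus S$ and $|q|$ below a fixed bound. Put $\Sigma=B\setminus O$. It is compact, and all points of $u(\Sigma)$ are flexible in $Y$.

Cover $\Sigma$ by finitely many small coordinate discs $\Delta_a$, each with the following data:

- a product chart $W_a\subset Y$ containing $u(\overline{\Delta_a})$, and a map $G_a$ as in Definition 2.2;
- a holomorphic frame of $E$ near $\overline{\Delta_a}$ in which $\frac12\|q\|\le|q|\le2\|q\|$.

Fix $\rho>0$ so small that $\Phi$ is defined near $E(6\rho)$ and satisfies the following on $E(6\rho)$:

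- (i) $\Phi(z,q)\in Y$ for $z\notin S$;
- (ii) $D_q\Phi(z,q)$ is surjective for $z\in\Sigma$;
- (iii) $\Phi(z,q)\in W_a$ for $z\in\overline{\Delta_a}$.

Over $\overline{\Delta_a}$ we have
$$E(\rho)\subset\{\|q\|\le2\rho\}\subset\{\|q\|\le3\rho\}\subset E(6\rho).$$
Let $\varphi_a(z,q)$ be the fibre coordinate of $\Phi$ in $W_a$. Rescale $G_a$ so that its radius $R$ exceeds the maximum of $\|\partial_{\bar z}\varphi_a\|$ on $\overline{\Delta_a}\times\{\|q\|\le3\rho\}$.

All these data are now fixed. Let $0<\theta<1/2$ be a small parameter. The constants below, including those in $O(\cdot)$, depend only on the fixed data. So does the meaning of "$\theta$ small".

**Step 2. Modification over one disc.** Let
$$D=\{|z-c|\le\sigma\}\subset\Delta_a\cap\operatorname{int}\Sigma,\qquad 0<\sigma\le\theta.$$
Drop the index $a$ and put $\zeta=z-c$. Call $D^-=\{|\zeta|\le(1-\theta)\sigma\}$ the *core* of $D$, and $\{(1-\theta)\sigma\le|\zeta|\le\sigma\}$ its *collar*.

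For $z\in D$ and $\|q\|\le3\rho$, Taylor's formula gives
$$\varphi(z,q)=\varphi(c,q)+\alpha(q)\zeta+\beta(q)\bar\zeta+O(\sigma^2),\tag{4}$$
where $\alpha(q)=\partial_z\varphi(c,q)$ and $\beta(q)=\partial_{\bar z}\varphi(c,q)$. These coefficients are uniformly bounded. They are holomorphic in $q$, since $\varphi$ is smooth and holomorphic in $q$. Define
$$H(z,q)=G\bigl(z,\ \varphi(c,q)+\alpha(q)\zeta,\ \beta(q);\ \sigma^2/\zeta\bigr).$$
For $\theta$ small, the first three arguments stay in a fixed compact subset of the domain of $G$. The last argument is a holomorphic map $D\to\mathbb P^1$. So $H$ is holomorphic in $(z,q)$, including at $\zeta=0$, and it takes values in $Y$.

On the collar,
$$|\sigma^2/\zeta|\le2\sigma,\qquad |\sigma^2/\zeta-\bar\zeta|=\frac{\sigma^2-|\zeta|^2}{|\zeta|}\le4\theta\sigma.$$
For $\theta$ small, $H$ therefore takes values in $W$ over the collar. Let $h$ be its fibre coordinate there. By (1), (4) and $\sigma\le\theta$,
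$$h-\varphi=\beta(q)\,(\sigma^2/\zeta-\bar\zeta)+O(\sigma^2)=O(\theta\sigma)\qquad(\|q\|\le3\rho).\tag{5}$$
Cauchy's estimate in $q$ gives
$$D_qh-D_q\varphi=O(\theta\sigma)\qquad(\|q\|\le2\rho).\tag{6}$$

Choose a smooth function $\eta:D\to[0,1]$ that equals $1$ near $D^-$, vanishes near $\partial D$, and satisfies $|d\eta|\le2/(\theta\sigma)$. Over the core, replace $\Phi$ by $H$. Over the collar, replace it by the map with fibre coordinate
$$\psi=\varphi+\eta\,(h-\varphi).$$
This map takes values in $W\subset Y$, because the fibre of a product chart is convex. The pieces fit together to a smooth map that is holomorphic in $q$ and equals $\Phi$ near $\partial D$.

Since $\partial_{\bar z}h=0$, estimates (5) and (6) give, over the collar and for $\|q\|\le2\rho$,
$$\partial_{\bar z}\psi=(1-\eta)\,\partial_{\bar z}\varphi+(\partial_{\bar z}\eta)(h-\varphi)=O(1),\qquad D_q\psi-D_q\varphi=O(\theta^2).\tag{7}$$

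**Step 3. Modification over most of $\Sigma$.** Up to a set of measure zero, $\Sigma$ is the disjoint union of the open sets
$$(\Delta_a\cap\operatorname{int}\Sigma)\setminus\bigcup_{a'<a}\overline{\Delta_{a'}}.$$
Apply Vitali's covering theorem in each of them. We obtain finitely many pairwise disjoint closed discs $D_j$ as in Step 2 with
$$\operatorname{area}\Bigl(\Sigma\setminus\bigcup_jD_j\Bigr)\le\theta.$$
The collar of $D_j$ has area at most $C\theta\operatorname{area}(D_j)$. Since the discs are disjoint, the compact set
$$N_\theta=\Sigma\setminus\bigcup_j\operatorname{int}D_j^-$$
has area $O(\theta)$.

Perform Step 2 over every $D_j$, and keep $\Phi$ elsewhere. We obtain a smooth map $\Psi:E(\rho)\to X$ over $B$, holomorphic in $q$, with these properties:

- $\Psi(z,q)\in Y$ for $z\notin S$;
- $\Psi$ is given by (3) near $S$;
- $\Psi$ is holomorphic in $(z,q)$ over a neighbourhood of $\overline O\cup\bigcup_jD_j^-$, which is the closure of $B\setminus N_\theta$.

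Consider $\bar\partial\Psi$ on the total space of $E$. It vanishes on vectors tangent to the fibres of $E$. It takes values in $T_{X/B}$, because $\pi\circ\Psi$ is holomorphic. So it is an intrinsically defined element
$$\bar\partial\Psi(z,q)\in\Lambda^{0,1}_z\otimes T_{X/B,\Psi(z,q)}.$$
In holomorphic charts and frames it is $\partial_{\bar z}\Psi\,d\bar z$, with $q$ held fixed.

Suppose $z\in N_\theta$. By (ii), compactness and (7), for $\theta$ small the map $D_q\Psi(z,q)$ is surjective and has a uniformly bounded right inverse. Also, $\bar\partial\Psi(z,q)$ is uniformly bounded. Both bounds are measured in the finitely many charts $W_a$.

For $z\in N_\theta$, let $A(z,q)\in\Lambda^{0,1}_z\otimes E_z$ be the solution of least norm of
$$D_q\Psi(z,q)\,A(z,q)=\bar\partial\Psi(z,q).\tag{8}$$
For $z\notin N_\theta$, put $A(z,q)=0$. Then (8) holds on all of $E(\rho)$.

The least-norm solution depends continuously on the surjective linear map and on the right-hand side. It vanishes near the boundary of $N_\theta$, where $\Psi$ is holomorphic. Hence $A$ is continuous on $E(\rho)$, and
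$$|A|\le C,\qquad A(z,\cdot)=0\ \text{ for } z\notin N_\theta,\tag{9}$$
with $C$ independent of $\theta$.

**Step 4. Solving the equation.** Let $\mathcal K\subset C^0(B,E)$ be the closed ball of radius $\rho$. With $Q$ as in (F4), define
$$T(v)=-Q\bigl(A(\cdot,v(\cdot))\bigr),\qquad v\in\mathcal K.$$
The operator $Q$ does not depend on $\theta$. By (9) and the area bound,
$$\|T(v)\|_{C^0}\le C_1\|T(v)\|_{W^{1,4}}\le C_2\operatorname{area}(N_\theta)^{1/4}\le C_3\,\theta^{1/4}.$$
Fix a small $\theta$ with $C_3\theta^{1/4}<\rho$. Then $T$ maps $\mathcal K$ into itself. It is continuous, since $A$ is uniformly continuous on the compact set $E(\rho)$. Its image is relatively compact by (F4).

By Schauder's theorem, $T$ has a fixed point $v$. It satisfies
$$v\in W^{1,4}(B,E),\qquad |v|<\rho,\qquad \bar\partial v+A(z,v)=0.$$

Put $f(z)=\Psi(z,v(z))$. This is a continuous section of $\pi$, of class $W^{1,4}$ in local charts. Since $\Psi$ is holomorphic in $q$, the chain rule and (8) give
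$$\bar\partial f=\bar\partial\Psi(z,v)+D_q\Psi(z,v)\,\bar\partial v=D_q\Psi(z,v)\bigl(A(z,v)+\bar\partial v\bigr)=0$$
almost everywhere. By Weyl's lemma, $f$ is holomorphic.

By Step 3, $f(B\setminus S)\subset Y$. Near $s\in S$ we have $A=0$, so $v$ is holomorphic there. Formula (3) then reads $f(z)=u(z)+z^mv_i(z)$. Thus $f$ agrees with $u$ to order $m$ at $s$. ∎

## 4. Proofs of Theorem A and Corollary B

### Theorem A(b) over $\mathbb C$

Replace $X$ by a resolution that is an isomorphism over $U$, and replace each $x_i$ by a point above it. We may thus assume that $X$ is smooth. By adding two pairs $(t_i,x_i)$ with distinct points $x_i\in U$, we ensure that any solution is nonconstant.

Let $U^0\subset U$ be as in Lemma 2.1, and let $d$ be the order of $\pi_1(U^0)$. Fix $x_0\in U^0$.

For each $i$, choose a holomorphic map $\gamma_i$ from a neighbourhood of the closed unit disc to $X$, with
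$$\gamma_i(0)=x_i,\qquad \gamma_i(z)\in U^0\ \text{ for }z\ne0.$$
A small piece of a general line through $x_i$ in local coordinates will do. The loop $z\mapsto\gamma_i(z^d)$, $|z|=1$, is the $d$-th power of a loop in $U^0$. It is therefore homotopic in $U^0$ to the constant loop at $x_0$.

Choose disjoint closed coordinate discs $\{|z_i|\le2\}\subset\mathbb P^1$ centred at the $t_i$. Define a continuous map $u:\mathbb P^1\to X$ as follows:

- on $|z_i|\le1$, put $u=\gamma_i(z_i^d)$;
- on $1\le|z_i|\le2$, use the homotopy above;
- elsewhere, put $u=x_0$.

Then $u$ is holomorphic near $S=\{t_1,\dots,t_r\}$, it sends $t_i$ to $x_i$, and it maps $\mathbb P^1\setminus S$ into $U^0$.

Regard $u$ as a section of $\mathbb P^1\times X\to\mathbb P^1$, and put $Y=\mathbb P^1\times U^0$. Every point of $U^0$ lies on a very free curve contained in $U^0$. By Lemma 2.3, every point of $Y$ is flexible in $Y$.

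Proposition 3.1 gives a holomorphic map $f:\mathbb P^1\to X$ with $f(t_i)=x_i$ and $f(\mathbb P^1\setminus S)\subset U^0$. It is algebraic by Chow's theorem. ∎

### Theorem A(a) over $\mathbb C$

Let $x_1,\dots,x_r\in U$ with $r\ge1$, and choose distinct $t_0,t_1,\dots,t_r\in\mathbb P^1$. Let $\mathcal H$ be the scheme of morphisms $g:\mathbb P^1\to U$ with $g(t_i)=x_i$ for $1\le i\le r$. By part (b) with $X=U$, the evaluation map
$$e:\mathcal H\to U,\qquad g\mapsto g(t_0),$$
is surjective on complex points.

The set $\mathcal H(\mathbb C)$ is covered by countably many smooth irreducible locally closed subschemes of finite type. The set $U(\mathbb C)$ is not a countable union of proper Zariski closed subsets. Hence one of these subschemes, say $M$, dominates $U$.

By generic smoothness, the differential of $e|_M$ is surjective at some $g\in M$. This differential factors through the evaluation map
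$$H^0\bigl(\mathbb P^1,g^*T_U(-t_1-\dots-t_r)\bigr)\longrightarrow T_{U,g(t_0)},$$
which is therefore surjective. Writing $g^*T_U=\bigoplus_j\mathcal O(a_j)$, we get $a_j\ge r\ge1$ for all $j$. So $g$ is very free and passes through all the $x_i$. ∎

### Theorem A over any $k$

The varieties, the given points, and one very free curve in $U$ are all defined over an algebraically closed subfield $k_0\subset k$ of finite transcendence degree over $\mathbb Q$. Embed $k_0$ in $\mathbb C$.

In each degree, the maps satisfying the conclusion of (a), or of (b), form a constructible subset of a Hom scheme of finite type over $k_0$. This follows from Chevalley's theorem and the openness of very freeness. The formation of this subset commutes with extension of algebraically closed fields.

In some degree the subset has a complex point. It therefore has a $k_0$-point, which gives the required map over $k$. ∎

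**Remark 4.1.** Theorem A also holds for separated varieties that are not quasi-projective. The Hom spaces are then algebraic spaces, and (F2) holds with the same proof. Chow's lemma and resolution give a proper birational morphism $\mu:X'\to X$ with $X'$ smooth and quasi-projective. Over $U$, it is an isomorphism outside a subset of codimension at least two. By (F2), $U'=\mu^{-1}(U)$ is rationally connected. Part (b) for $(X',U')$ gives (b) for $(X,U)$. For (a), compose the dominating family $M$ for $U'$ with $\mu$, and apply the same argument with differentials.

### Proof of Corollary B

We first show that $X^{\rm sm}$ is rationally connected. For curves this is clear, and for surfaces it is [KM, 1.6]. In general we make the standard reduction to the theorem of [ZXu] stated in the introduction. That theorem is independent of the choice of $k$, by the descent argument just given.

By [BCHM, Corollaries 1.4.3 and 1.3.2], $X$ has a small $\mathbb Q$-factorialization, and this is a Mori dream space. Its anticanonical divisor is big. The ample model of that divisor gives a birational map $X\dashrightarrow X'$ whose inverse contracts no divisor, with $X'$ normal and $-K_{X'}$ an ample $\mathbb Q$-Cartier divisor.

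Choose $\Gamma\ge\Delta$ with $(X,\Gamma)$ klt and $K_X+\Gamma\sim_{\mathbb Q}0$. Let $\Gamma'$ be its pushforward to $X'$. Then $(X,\Gamma)$ and $(X',\Gamma')$ are crepant birational. Hence $(X',\Gamma')$ is klt, and $X'$ is a klt Fano variety. By [ZXu], its smooth locus contains a very free curve.

There is a smooth open subset of $X'$, with complement of codimension at least two, that is isomorphic to an open subset of $X$. By (F2), it contains a very free curve. So $X^{\rm sm}$ is rationally connected. By (F2) again, so is $X^{\rm sm}\setminus Z$.

Now apply Theorem A(a) to $X^{\rm sm}$, and Theorem A(b) to $X^{\rm sm}\setminus Z\subset X$. ∎

## 5. Sections of fibrations

### Proof of Theorem C

Replace $X$ by a resolution that is an isomorphism over $Y$. The given holomorphic or formal germs lift, by the valuative criterion of properness applied to $\mathbb C\{z\}$ or $\mathbb C[[z]]$. Agreement to order $m$ on the resolution implies agreement to order $m$ on $X$.

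The differential of $\pi$ is surjective at every point through which a holomorphic or formal section passes. We may therefore also replace $X$ by the open subset where $\pi$ is smooth.

**(a)** Let $S_0$ be the finite set of points $b$ for which $Y_b$ is not a rationally connected variety. Near each $b\in S_0\setminus S$, work in a product chart of $Y$ around $u(b)$. Using a cutoff function, modify $u$ so that its fibre coordinate is constant near $b$. The new section is still $S$-integral, is unchanged near $S$, and is holomorphic near $S'=S\cup S_0$.

By Theorem A(a), every point of $Y$ over $B\setminus S_0$ lies on a very free curve in its fibre. By Lemma 2.3, all these points are flexible in $Y$.

Proposition 3.1, applied with $S'$, gives a holomorphic section $f$ that agrees with $u$ to order $m$ along $S'$ and maps $B\setminus S'$ into $Y$. For $b\in S'\setminus S$ we have $f(b)=u(b)\in Y$. So $f$ is $S$-integral. It is algebraic by Chow's theorem.

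**(b)** In a product chart, $\gamma_s$ is given by formal power series. Choose a local function $\kappa$ that vanishes on $X\setminus Y$ and satisfies $\kappa\circ\gamma_s\neq0$. Truncate the series at an order greater than both $m$ and $\operatorname{ord}(\kappa\circ\gamma_s)$. We may thus assume that $\gamma_s$ is holomorphic and maps a punctured neighbourhood of $s$ into $Y$. By (a), it suffices to extend these germs to a continuous $S$-integral section.

*Case 1.* By (F3), there is a finite set $S'\supset S$ such that $Y$ is a topological fibre bundle over $B\setminus S'$. Its fibre is connected and simply connected. At each point of $S'\setminus S$, choose a local holomorphic section of $Y$. One exists because $\pi$ is smooth and the fibre of $Y$ there is nonempty.

We now have a section over small disjoint closed discs around the points of $S'$. Triangulate the complementary compact surface. The section extends from the boundary over the vertices and edges because the fibre is connected. It extends over the triangles because the fibre is simply connected.

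*Case 2.* Let $u$ be a continuous section, and let $s\in S$. Choose a connected, relatively compact open set $V\subset Y_s$ containing $u(s)$ and $\gamma_s(s)$. A submersion is differentiably a product near any compact subset of a fibre. So, for a small disc $\Delta$ around $s$, there is an open embedding $\Delta\times V\to Y$ over $\Delta$ extending the inclusion of $V$.

Over a smaller disc $\{|z|\le\varepsilon\}$, both $u$ and $\gamma_s$ are given by maps to $V$. The loops $u|_{|z|=\varepsilon}$ and $\gamma_s|_{|z|=\varepsilon/2}$ are contractible in the connected manifold $V$, so they are homotopic there. Replace $u$ by $\gamma_s$ on $|z|\le\varepsilon/2$, and by this homotopy on the annulus $\varepsilon/2\le|z|\le\varepsilon$. Doing this for every $s\in S$ gives the required section. ∎

### Proof of Corollary D

Embed $U$ in $\mathbb P^N_F$, and let $X$ be its closure in $\mathbb P^N\times B$. Choose an open set $Y\subset X$ that is smooth over $B$ and has generic fibre $U$. By spreading out a very free curve, we see that $Y_b$ is a rationally connected variety for all but finitely many $b$.

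Let $(P_b)$ be an adelic point of $U$. Choose a finite set $S$ such that $P_b\in Y(\widehat{\mathcal O}_{B,b})$ for $b\notin S$. In particular, $\pi(Y)\supset B\setminus S$. For $s\in S$, properness extends $P_s$ to a formal section $\gamma_s$ of $X$.

As $S$ and $m$ increase, a neighbourhood basis of $(P_b)$ is given by two conditions: integrality in $Y$ outside $S$, and agreement with each $\gamma_s$ to order $m$. By case (1) of Theorem C(b), each such neighbourhood contains an $F$-point.

For the last assertion, a smooth projective rationally connected complex variety is simply connected [De, Corollary 4.18]. Removing a closed subset of codimension at least two preserves simple connectedness. It preserves rational connectedness by (F2). ∎

### A topological hypothesis is necessary

Consider the log del Pezzo surface
$$X=\{x_0x_1x_2=x_3^3\}\subset\mathbb P^3.$$
The triple cover $\mathbb P^2\to X$, $[a:b:c]\mapsto[a^3:b^3:c^3:abc]$, is étale over $X^{\rm sm}$. The germ $\gamma(t)=[t:t^2:1:t]$ maps a punctured disc into $X^{\rm sm}$.

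Suppose that $f:\mathbb P^1\to X$ agrees with $\gamma$ modulo $t^2$ and maps $\mathbb P^1\setminus\{0\}$ into $X^{\rm sm}$. Since $\mathbb A^1$ is simply connected, $f$ lifts to $\mathbb P^2$. Then $f^*(x_0/x_2)$ is a cube, although it has a simple zero at $0$. This is a contradiction.

So simple connectedness cannot be omitted from case (1) of Theorem C(b), or from Corollary D. Likewise, the points in Theorem A(b) cannot be replaced by arbitrary jets, even for log del Pezzo surfaces.
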